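\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\scalar}[1]{\left\langle #1 \right\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{Centroid Bodies Determine the Small-Ball Probabilities\\ of Log-Concave Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be centered log-concave random vectors, and suppose that the moments of each linear functional of $Y$ are bounded by those of the same functional of $X$. We show that $\P(Y\in CK)\geq\P(X\in K)$ for every symmetric convex set $K$, where $C$ is universal. Thus the one-dimensional marginals determine the whole distribution of every norm, from the smallest balls to the upper tail, up to a universal dilation and with no loss in probability. The main step is to prove that, on logarithmic average, a ball around a random point of a log-concave measure is at least as heavy as the heaviest ball of $100$ times smaller radius.
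\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\Real^n$. We call it centered if $\E X=0$, isotropic if moreover its covariance matrix is the identity, and log-concave if it has a density $e^{-V}$ with $V:\Real^n\to\Real\cup\{+\infty\}$ convex. The Euclidean norm, its unit ball and the standard Gaussian measure are written $|\cdot|$, $B_2^n$ and $\gamma_n$. The letters $C,c$ stand for positive universal constants, not necessarily the same at each appearance. For $p\geq2$, the $L_p$-centroid body $Z_p(X)$ has support function
\[
h_{Z_p(X)}(\theta)=\big(\E|\scalar{X,\theta}|^p\big)^{1/p}.
\]
A \emph{ball} will mean a closed, convex, origin-symmetric set $K\subset\Real^n$, possibly unbounded. The mass of its heaviest translate is
\[
\M_X(K):=\sup_{x\in\Real^n}\P(X\in x+K).
\]

The bodies $Z_p(X)$ encode only one-dimensional marginals, yet they have repeatedly been found to control high-dimensional quantities. Paouris \cite{Paouris} used them to bound $\P(|X|\leq\eps\sqrt n)$ for isotropic log-concave $X$. Gu\'edon and E.~Milman \cite{GM} derived deviation estimates for $|X|$ from two-sided inclusions between $Z_p(X)$ and Euclidean balls. Klartag and E.~Milman \cite{KM} showed that the inner inclusion can be arranged by adding to $X$ a randomly rotated independent copy. This brought small balls and large deviations of the Euclidean norm into one framework. The Euclidean small-ball problem is now well understood: see the solution of the slicing problem by Klartag and Lehec \cite{KL}, and the estimates of Bizeul \cite{Bizeul} and of Brazitikos and E.~Milman \cite{BM}.

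Much less is known for a general norm. Zhang \cite{Zhang} recently proved Lata{\l}a's conjecture on weak and strong moments, which bounds the upper tail in terms of the expectation and the bodies $Z_p(X)$. On the small-ball side, a precise theory is available for Gaussian measures (Kuelbs and Li \cite{KuelbsLi}, Mourtada \cite{Mourtada}), where one can use isoperimetry and the Cameron--Martin formula. One is led to ask how much the centroid bodies of an arbitrary log-concave vector know about the distribution of an arbitrary norm. Up to a universal dilation, they know all of it.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be centered random vectors in $\Real^n$, with $X$ log-concave, and assume that
\begin{equation}\label{eq:dom}
Z_p(Y)\subset Z_p(X)\qquad\forall p\geq2 .
\end{equation}
Then for every ball $K$:
\begin{enumerate}
\item $\M_Y(CK)\geq\M_X(K)$.
\item If $Y$ is log-concave as well, then $\P(Y\in CK)\geq\M_X(K)\geq\P(X\in K)$.
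\end{enumerate}
\end{thm}

\begin{rem}
Conversely, if $\P(Y\in K)\geq\P(X\in K)$ for all symmetric slabs $K$, then (\ref{eq:dom}) holds. So for centered log-concave vectors, a comparison on slabs extends to all balls. Log-concavity of $X$ cannot be dropped. A vector which is standard Gaussian with probability $1/2$, and zero otherwise, has essentially the Gaussian centroid bodies, but gives every ball mass at least $1/2$.
\end{rem}

The small-ball content of Theorem \ref{thm:main} comes from the following statement about a single measure.

\begin{thm}\label{thm:typical}
Let $X$ be log-concave with law $\mu$. Then for every ball $K$,
\begin{equation}\label{eq:typical}
\E\log\mu(X+100K)\geq\log\M_X(K).
\end{equation}
Consequently, if $X'$ is an independent copy of $X$, then
\begin{equation}\label{eq:transfer}
\P(X-X'\in100K)\geq\M_X(K),
\end{equation}
and if $X$ is centered, then
\begin{equation}\label{eq:anderson}
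\P(X\in100K)\geq\M_X(K).
\end{equation}
\end{thm}

When $K$ shrinks to a point, (\ref{eq:typical}) and (\ref{eq:anderson}) become, up to the value of the constant, the inequalities of Bobkov--Madiman \cite{BobkovMadiman} and Fradelizi \cite{Fradelizi}. These compare the entropy, and the density at the barycenter, with the maximal density, within a factor $e^n$. Theorem \ref{thm:typical} gives such a comparison at every resolution, with no dependence on $n$. Inequality (\ref{eq:anderson}) is a form of Anderson's inequality \cite{Anderson} which requires no symmetry of the measure. Inequality (\ref{eq:transfer}) is known for even measures, by the peakedness theorem of Olkin and Tong \cite{OT}. Without evenness, the elementary bound is $\P(X-X'\in2K)\geq\M_X(K)^2$, and a square is similarly lost in the transference step of \cite{KM}. For Gaussian measures, randomly centered balls were studied by Dereich and Lifshits \cite{DL}.

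\medskip
Some consequences follow. As usual, an isotropic $X$ is called $\psi_2$ with constant $b$ if $Z_p(X)\subset b\sqrt p\,B_2^n$ for all $p\geq2$.

\begin{cor}\label{cor:main}
Let $X,Y$ be centered and log-concave, and let $K$ be a ball.
\begin{enumerate}
\item If $b^{-1}Z_p(X)\subset Z_p(Y)\subset bZ_p(X)$ for all $p\geq2$, then for every norm and every $t\geq0$,
\[
\P\big(\|X\|\leq t/(Cb)\big)\leq\P\big(\|Y\|\leq t\big)\leq\P\big(\|X\|\leq Cbt\big).
\]
In particular, $(\E\|X\|^q)^{1/q}$ and $(\E\|Y\|^q)^{1/q}$ are within a factor $Cb$ of each other for every $q\neq0$, negative or positive.
\item If $Z_p(X)\supset b^{-1}\sqrt p\,B_2^n$ for all $p\geq2$, then $\M_X(K)\leq\gamma_n(CbK)$. If $Z_p(X)\subset b\sqrt p\,B_2^n$ for all $p\geq2$, then $\P(X\in CbK)\geq\gamma_n(K)$.
\item Let $X$ be isotropic and $\psi_2$ with constant $b$, and let $X'$ be an independent copy. For all $U\in O(n)$ outside a set of Haar measure $e^{-c_bn}$, and for all balls $K$ at once,
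\[
\gamma_n(c_bK)\leq\P\big(X+U(X')\in K\big)\leq\frac{\vol(C_bK\cap\sqrt nB_2^n)}{\vol(\sqrt nB_2^n)},
\]
where $c_b,C_b>0$ depend only on $b$.
\end{enumerate}
\end{cor}

All of these statements are isomorphic. They do not yield thin-shell estimates, and they leave open the infimum convolution conjecture of Lata{\l}a and Wojtaszczyk \cite{LW}. We have not tried to optimize constants.

The proof rests on a decomposition, given in Section \ref{sec:key}. Two measures of finite entropy with respect to a log-concave measure can be split simultaneously, at a cost comparable to their entropies, so that each piece of the first is no more spread out than a fixed multiple of the matching piece of the second. The splitting is found by maximizing a superadditive score. To analyze a near-maximizer we use the combination of displacement convexity and resampling of labels from Zhang's proof \cite[Section 2]{Zhang}; Lemma \ref{lem:zhang} is an adaptation of his argument. In Section \ref{sec:typical} the decomposition yields Theorem \ref{thm:typical}, because the errors at consecutive scales cancel exactly.

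To pass from $X$ to $Y$ we also need an auxiliary comparison of convex functions, Proposition \ref{prop:convex}. Its Gaussian case is van Handel's subgaussian comparison theorem \cite{vH}, and related results for unconditional measures are in \cite{Bednorz,BMM}. Lacking a reference in the generality we need, we prove it in Section \ref{sec:convex}. By itself it says nothing about small balls, as the convex order cannot rule out atoms.

\section{Key Proposition}\label{sec:key}

We write $H(P|Q)$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information. A \emph{label} is a random variable with finitely many values. Fix a log-concave law $\mu$ on $\Real^n$, and let $\mathcal P$ be the set of laws $P$ with finite second moment and $H(P|\mu)<\infty$. For $X\sim P$ put $\sigma(P)^2=\E|X-\E X|^2$. If a label $L$ equals $l$ with probability $p_l$, and $P_l$ is the law of $X$ given $L=l$, the chain rule reads
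\begin{equation}\label{eq:chain}
\sum_lp_lH(P_l|\mu)=I(L;X)+H(P|\mu).
\end{equation}

A \emph{test law} is a finitely supported probability measure $\rho$ on $B_2^n$. We measure the spread of $P$ by the maximal covariances
\[
\W(P,\rho):=\sup\big\{\E\scalar{\theta,X-\E X}\;;\;X\sim P,\ \theta\sim\rho\big\}\geq0,
\]
the supremum being over all couplings. Mixing couplings shows that, for any probability weights $p_l$,
\begin{equation}\label{eq:mix}
\sum_lp_l\W(P_l,\rho)\leq\W\Big(\sum_lp_lP_l,\rho\Big),\qquad
\sum_lp_l\W(P,\rho_l)\leq\W\Big(P,\sum_lp_l\rho_l\Big).
\end{equation}
In the first inequality the barycenters of the $P_l$ contribute nothing, since $\E\theta$ is the same for all $l$.

A \emph{splitting} of a pair $P,Q\in\mathcal P$ is a finite family $\mathcal S=(p_l,P_l,Q_l)$ of positive weights and laws with $\sum p_lP_l=P$ and $\sum p_lQ_l=Q$. A \emph{realization} of $\mathcal S$ is any triple $(L,X,U)$ such that $\P(L=l)=p_l$ and, given $L=l$, we have $X\sim P_l$ and $U\sim Q_l$. The quantities $I(L;X)$ and $I(L;U)$ depend only on $\mathcal S$. Define
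\[
\mathrm{score}(\mathcal S):=\inf I(L;X+U)-\tfrac34\big(I(L;X)+I(L;U)\big),\qquad
\Phi(P,Q):=\sup_{\mathcal S}\mathrm{score}(\mathcal S),
\]
where the infimum is over realizations. The trivial splitting shows that $\Phi(P,Q)\geq0$.

\begin{prop}\label{prop:key}
For all $P,Q\in\mathcal P$ and $\eta>0$, there are a splitting $(p_l,P_l,Q_l)$ and numbers $e_l\geq0$ with $\sum p_le_l\leq\eta$, such that
\begin{equation}\label{eq:cost}
I(L;X)\leq2H(P|\mu)+2H(Q|\mu)-4\Phi(P,Q)+\eta,
\end{equation}
and, for every $l$ and every test law $\rho$,
\begin{equation}\label{eq:spread}
\W(P_l,\rho)\leq18\,\W(Q_l,\rho)+e_l .
\end{equation}
\end{prop}

Log-concavity enters through the displacement convexity of entropy \cite{McCann}, \cite[Theorem 9.4.10]{AGS}. The version below, for finitely many measures, follows from the case of two by induction and gluing of couplings.

\begin{lem}[McCann]\label{lem:mccann}
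Given finitely many $P_l\in\mathcal P$ and probability weights $p_l$, there is a coupling of vectors $X_l\sim P_l$ for which the law $P^*$ of $\sum p_lX_l$ satisfies $H(P^*|\mu)\leq\sum p_lH(P_l|\mu)$.
\end{lem}

Two elementary devices will be used repeatedly. First, we say that $L'$ is the label $L$ \emph{resampled from} $Z$ if, given $Z$, it has the conditional law of $L$ and is independent of everything defined before. Then $(L',Z)$ has the law of $(L,Z)$, and data processing gives $I(L';X)\leq I(L;Z)$ for any previously defined $X$. Second, if $\theta$ is a label with values in $B_2^n$, Pinsker's inequality gives $\E|\E[\theta|X]-\E\theta|^2\leq2I(\theta;X)$. Hence, for $X\sim P$,
\begin{equation}\label{eq:pinsker}
\E\scalar{\theta,X-\E X}\leq\sigma(P)\sqrt{2I(\theta;X)} .
\end{equation}

\begin{lem}\label{lem:score}
Every splitting $\mathcal S=(p_l,P_l,Q_l)$ of $P,Q\in\mathcal P$ satisfies
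\begin{align}
\mathrm{score}(\mathcal S)&\leq\tfrac12\big(H(P|\mu)+H(Q|\mu)\big)-\tfrac14I(L;X),\label{eq:upper}\\
\mathrm{score}(\mathcal S)+\sum_lp_l\Phi(P_l,Q_l)&\leq\Phi(P,Q).\label{eq:super}
\end{align}
In particular, $\Phi$ is finite.
\end{lem}

\begin{proof}
By (\ref{eq:chain}), $P_l,Q_l\in\mathcal P$. Couple them by Lemma \ref{lem:mccann} with weights $1/2$. Applying (\ref{eq:chain}) to $(X+U)/2$, and then to $X$ and $U$, we get
\[
I(L;X+U)\leq\tfrac12\sum_lp_l\big(H(P_l|\mu)+H(Q_l|\mu)\big)
=\tfrac12\big(I(L;X)+I(L;U)+H(P|\mu)+H(Q|\mu)\big),
\]
which gives (\ref{eq:upper}).

Next, choose a splitting $\mathcal S_l$ of each pair $(P_l,Q_l)$, and consider the composite splitting, with label $(L,L_1)$. Any realization of it is a realization of $\mathcal S$, and given $L=l$ it is a realization of $\mathcal S_l$. Apply the identity $I(L,L_1;Z)=I(L;Z)+I(L_1;Z|L)$ to $Z=X+U$, $Z=X$ and $Z=U$. It shows that the composite score is at least $\mathrm{score}(\mathcal S)+\sum p_l\,\mathrm{score}(\mathcal S_l)$. Taking suprema over the $\mathcal S_l$ gives (\ref{eq:super}).
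\end{proof}

\begin{lem}\label{lem:zhang}
For all $P,Q\in\mathcal P$ and every test law $\rho$,
\[
\W(P,\rho)\leq18\,\W(Q,\rho)+6\,\sigma(P)\sqrt{\Phi(P,Q)} .
\]
\end{lem}

\begin{proof}
Let $\W_P(a)$ be the supremum defining $\W(P,\rho)$, restricted to couplings with $I(\theta;X)\leq a$, and define $\W_Q(a)$ likewise. These functions are non-negative and non-decreasing. They equal $\W(P,\rho)$ and $\W(Q,\rho)$ once $a$ exceeds the Shannon entropy of $\rho$.

Fix $a>16\Phi(P,Q)$. Take any couplings $(\theta,X)$ and $(\theta,U)$, with $\theta\sim\rho$, $X\sim P$, $U\sim Q$, $I(\theta;X)\leq a$ and $I(\theta;U)\leq a/12$. They define a splitting with label $\theta$. Its score is less than $a/16$, so it has a realization with
\[
I(\theta;X+U)\leq\tfrac34\cdot\tfrac{13}{12}a+\tfrac1{16}a=\tfrac78a .
\]
Let $\theta'$ be $\theta$ resampled from $X+U$. Then $\theta'\sim\rho$, and both $I(\theta';X)$ and $I(\theta';U)$ are at most $7a/8$. Therefore
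\begin{align*}
\E\scalar{\theta,X-\E X}+\E\scalar{\theta,U-\E U}&=\E\scalar{\theta',X-\E X}+\E\scalar{\theta',U-\E U}\\
&\leq\W_P(7a/8)+\W_Q(7a/8).
\end{align*}
Optimizing over the two initial couplings,
\[
\W_P(a)-\W_P(7a/8)\leq\W_Q(7a/8)-\W_Q(a/12).
\]
Now fix $a_0>16\Phi(P,Q)$ and put $a_j=(8/7)^ja_0$ for $j\in\mathbb Z$. Since $(8/7)^{19}>12$,
\[
\W_P(a_j)-\W_P(a_{j-1})\leq\W_Q(a_{j-1})-\W_Q(a_{j-19})\qquad\forall j\geq1 .
\]
When we sum over $j$, each increment $\W_Q(a_i)-\W_Q(a_{i-1})$ occurs at most $18$ times. Hence $\W(P,\rho)\leq18\,\W(Q,\rho)+\W_P(a_0)$. By (\ref{eq:pinsker}), $\W_P(a_0)\leq\sigma(P)\sqrt{2a_0}$, and we let $a_0$ decrease to $16\Phi(P,Q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Take a splitting whose score is at least $\Phi(P,Q)-\delta$. By (\ref{eq:upper}), it satisfies (\ref{eq:cost}) as soon as $4\delta\leq\eta$. By (\ref{eq:super}), $\sum p_l\Phi(P_l,Q_l)\leq\delta$. Lemma \ref{lem:zhang} gives (\ref{eq:spread}) with $e_l=6\sigma(P_l)\sqrt{\Phi(P_l,Q_l)}$. Since $\sum p_l\sigma(P_l)^2\leq\sigma(P)^2$, the Cauchy--Schwarz inequality gives $\sum p_le_l\leq6\sigma(P)\sqrt\delta$, which is at most $\eta$ for small $\delta$.
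\end{proof}

\section{Typical Balls}\label{sec:typical}

Throughout this section, $X\sim\mu$ is log-concave with compact support, and $K$ is a bounded symmetric polytope with $\mu(K)=e^{-D}>0$. After scaling $X$ and $K$ together, we may assume that $B_2^n\subset K$. Let $\|\cdot\|$ be the norm with unit ball $K$, and let $Q$ be $\mu$ conditioned on $K$, so that $H(Q|\mu)=D$. Put $\Phi=\Phi(\mu,Q)$. For $s>0$, consider the rate--distortion function
\[
\R(s):=\inf\big\{I(L;X)\;;\;L\text{ is a label in }\Real^n,\ \|X-L\|\leq s\text{ almost surely}\big\}.
\]
It is non-increasing, and finite by compactness. We bound $\Phi$ from both sides in terms of $\R$.

\begin{lem}\label{lem:above}
$\R(37)\leq2D-4\Phi$.
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:key} to $(\mu,Q)$, and let $m_l$ be the barycenter of $P_l$. Write $\|v\|=\max_{\theta\in T}\scalar{\theta,v}$ with $T\subset B_2^n\setminus\{0\}$ finite. Fix $l$, and let $X_l\sim P_l$. If $\|X_l-m_l\|>36$, let $\theta\in T$ attain this norm, and otherwise let $\theta=0$. Denote the law of $\theta$ by $\rho$. Since $Q_l$ is supported in $K$, we have $\W(Q_l,\rho)\leq2\P(\theta\neq0)$. So (\ref{eq:spread}) gives
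\[
\E\big(\|X_l-m_l\|-36\big)_+=\E\scalar{\theta,X_l-m_l}-36\,\P(\theta\neq0)\leq\W(P_l,\rho)-18\,\W(Q_l,\rho)\leq e_l .
\]
Consequently, the event $B=\{\|X-m_L\|>37\}$ has probability at most $\eta$.

Fix a finite set $F$, independent of $\eta$, such that $F+K$ contains the support of $\mu$. On $B$, let $N$ be a point of $F$ with $\|X-N\|\leq1$, and off $B$ let $N$ be an extra symbol. The Shannon entropy of $N$ tends to $0$ with $\eta$. The label which equals $N$ on $B$ and $m_L$ off $B$ is within distance $37$ of $X$. It is a function of $(L,N)$, so its mutual information with $X$ is at most $I(L;X)+o(1)$. Now use (\ref{eq:cost}) and let $\eta\to0$.
\end{proof}

\begin{lem}\label{lem:below}
$\Phi\geq\R(s+2)-\frac34\R(s)$ for every $s>0$.
\end{lem}

\begin{proof}
Let $L$ be a label with $\|X-L\|\leq s$. Split $\mu$ according to $L$, and take $Q_l=Q$ for all $l$, so that $I(L;U)=0$. Given any realization, let $L'$ be $L$ resampled from $X+U$. As $\|X+U-L\|\leq s+1$ almost surely, the same bound holds for $\|X+U-L'\|$, and so $\|X-L'\|\leq s+2$. It follows that
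\[
I(L;X+U)\geq I(L';X)\geq\R(s+2).
\]
Thus $\Phi\geq\R(s+2)-\frac34I(L;X)$, and it remains to optimize over $L$.
\end{proof}

\begin{prop}\label{prop:compact}
$\R(43)\leq D$, and $\E\log\mu(X+86K)\geq\log\mu(K)$.
\end{prop}

\begin{proof}
The two lemmas combine to give
\[
\R(37)+\R(s+2)\leq2D+3\big(\R(s)-\R(s+2)\big).
\]
Average this over $s=37,39,41$, using $\R(s+2)\geq\R(43)$ on the left. The right side telescopes, and we obtain
\[
\R(37)+\R(43)\leq2D+\R(37)-\R(43).
\]
This is the first assertion.

If $\|X-L\|\leq43$, then the law $P_l$ of $X$ given $L=l$ is supported in $l+43K$, so $H(P_l|\mu)\geq-\log\mu(l+43K)$. Moreover $L+43K\subset X+86K$. Hence $I(L;X)\geq-\E\log\mu(X+86K)$, and the second assertion follows.
\end{proof}

\section{Convex Functions}\label{sec:convex}

Put $\Lambda_X(\xi)=\log\E e^{\scalar{\xi,X}}$, and let $\Lambda_X^*$ be its Legendre transform.

\begin{prop}\label{prop:convex}
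Let $X\sim\mu$ be centered and log-concave, and let $Y$ be any random vector with $\Lambda_Y\leq\Lambda_X$. Then $\E f(Y)\leq\E f(10^4X)$ for every lower semi-continuous convex $f:\Real^n\to[0,\infty]$.
\end{prop}

We first use the Key Proposition to construct measures with prescribed barycenter and small spread.

\begin{lem}\label{lem:shift}
Let $z$ be an interior point of the support of $\mu$, let $Q\in\mathcal P$ and $\eta>0$. There is $P^*\in\mathcal P$ with barycenter $z$ such that
\[
H(P^*|\mu)\leq3\Lambda_X^*(z)+2H(Q|\mu)+\eta,
\]
and $\W(P^*,\rho)\leq18\,\W(Q,\rho)+\eta$ for all test laws $\rho$.
\end{lem}

\begin{proof}
An integrable log-concave function decays exponentially, so $\{\Lambda_X<\infty\}$ is open. Since $z$ is interior, $\scalar{\xi,z}-\Lambda_X(\xi)$ attains its maximum over $\xi$. The corresponding exponential tilt $P$ of $\mu$ has barycenter $z$ and $H(P|\mu)=\Lambda_X^*(z)$.

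Split $(P,Q)$ by Proposition \ref{prop:key}, and let $P^*$ be the law of $\sum p_lX_l$ provided by Lemma \ref{lem:mccann}. Its barycenter is $z$, and the entropy bound follows from (\ref{eq:chain}) and (\ref{eq:cost}). Any coupling of $\theta\sim\rho$ with $\sum p_lX_l$ extends to a coupling of $\theta$ with all of the $X_l$. Hence, by (\ref{eq:spread}) and (\ref{eq:mix}),
\[
\W(P^*,\rho)\leq\sum_lp_l\W(P_l,\rho)\leq18\sum_lp_l\W(Q_l,\rho)+\eta\leq18\,\W(Q,\rho)+\eta .\qedhere
\]
\end{proof}

We now set up the proof of Proposition \ref{prop:convex}. The hypothesis forces $Y$ to be integrable and centered. By monotone convergence, it is enough to treat a maximum $f$ of finitely many affine functions. Replacing $Y$ by its conditional expectation given the index of a maximizing function does not decrease $\E f(Y)$ and does not increase $\Lambda_Y$. So we may assume that $Y=y_A$, where $A$ is a label with $\P(A=i)=q_i>0$, $1\leq i\leq m$.

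Consider the set of conditional barycenters (compare \cite[Appendix B]{HST})
\[
\mathcal C:=\big\{(\E[X|A=i])_{i\leq m}\;;\;\text{all couplings of $X$ and $A$}\big\}\subset\mathcal E:=\Big\{(x_i)\in(\Real^n)^m\;;\;\sum q_ix_i=0\Big\}.
\]
It is convex and compact, by weak-$*$ compactness of the set of conditional probabilities $(\P(A=i|X))_i$ in $L^\infty(\mu)^m$. It contains $0$ in its interior relative to $\mathcal E$. Indeed, if $(\theta_i)\in\mathcal E$ is non-zero, then $\theta_i\neq\theta_j$ for some $i,j$. Let $g$ be the sign of $\scalar{\theta_i-\theta_j,X}$ minus its mean. Perturbing the independent coupling by $\P(A=i|X)=q_i+\delta g$ and $\P(A=j|X)=q_j-\delta g$ makes $\E\scalar{\theta_A,X}$ positive.

If $(y_i)\in10^4\mathcal C$, then $Y=\E[10^4X|A]$ in some coupling, and Jensen's inequality finishes the proof. Assume the contrary. Then $(y_i)/\lambda$ is a boundary point of $\mathcal C$ for some $\lambda>10^4$. Take a supporting functional $(\theta_i)\in\mathcal E$ at this point, normalized so that $|\theta_i|\leq1$, and write $\theta=\theta_A$. We obtain a coupling, fixed from now on, in which
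\begin{equation}\label{eq:extremal}
\E[X|A]=Y/\lambda,\qquad\E\theta=0,\qquad w:=\E\scalar{\theta,X}>0,
\end{equation}
and $w$ is maximal among all couplings of $\theta$ with $X$.

A \emph{channel} is a label $L$ which is conditionally independent of $X$ given $A$. A channel $M$ \emph{refines} $L$ if $L$ is a function of $M$. The \emph{residual} of $L$ is
\[
r(L):=w-\E\scalar{\theta,\E[X|L]}=\E\scalar{\theta,X-\E[X|L]} .
\]
Let $\mu_l$ and $\rho_l$ be the laws of $X$ and $\theta$ given $L=l$. An improvement of one of the conditional couplings would increase $w$. Therefore
\begin{equation}\label{eq:residual}
r(L)=\sum_l\P(L=l)\,\W(\mu_l,\rho_l)\geq0 .
\end{equation}

The next lemma reduces the information carried by a refinement, at a small cost in its residual.

\begin{lem}\label{lem:compress}
Let $b>0$ and $k>1$. Let $L$ be a channel with $I(A;L)\leq b$, and let $M$ refine $L$ with $I(A;M)\leq kb$. Then for every $\eps>0$, some channel $N$ refining $L$ satisfies
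\[
I(A;N)\leq7b,\qquad r(N)\leq r(M)+\frac{18k}{\lambda}\,r(L)+\eps .
\]
\end{lem}

\begin{proof}
Fix $0<\eta\leq b$, and put $z_M=\E[Y|M]/k=(\lambda/k)\E[X|M]$. Since $\Lambda_Y\leq\Lambda_X$, the Gibbs variational principle gives
\[
\E\Lambda_X^*(\E[Y|M])\leq I(A;M)\leq kb .
\]
In particular $\E[Y|M]$ lies in the support of $\mu$. As $0$ is an interior point of the support, so is $z_M$. By convexity and $\Lambda_X^*(0)=0$, we have $\E\Lambda_X^*(z_M)\leq b$. Also $\E H(\mu_L|\mu)=I(X;L)\leq b$.

For each value $u$ of $M$, with corresponding value $l$ of $L$, let $P^*_u$ be given by Lemma \ref{lem:shift} with $z=z_u$ and $Q=\mu_l$. Given $M$, draw $V\sim P_M^*$ independently of $(A,X)$. Let $V_0$ be a finitely valued function of $V$ with $\E|V-V_0|\leq\eta$, and set $N=(L,V_0)$. This is a channel refining $L$, and
\[
I(A;N)\leq I(A;L)+I(M;V|L)\leq b+\E H(P_M^*|\mu)\leq b+5b+\eta\leq7b .
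\]

Let $\theta'$ be $\theta$ resampled from $N$. Since $\E\scalar{\theta',V_0}=\E\scalar{\theta,V_0}$,
\[
\E\scalar{\theta',V}+2\eta\geq\E\scalar{\theta,V}=\E\scalar{\theta,z_M}=\frac\lambda k\big(w-r(M)\big).
\]
The label $\theta'$ is conditionally independent of $X$ given $M$, and also given $N$. Thus
\[
\E\scalar{\theta',z_M}=\frac\lambda k\,\E\scalar{\theta',X}=\frac\lambda k\,\E\scalar{\E[\theta|N],\E[X|N]}=\frac\lambda k\big(w-r(N)\big).
\]
Let $\rho'_u$ be the law of $\theta'$ given $M=u$. Subtracting the last two displays,
\[
\frac\lambda k\big(r(N)-r(M)\big)\leq\E\scalar{\theta',V-z_M}+2\eta\leq\E\,\W(P^*_M,\rho'_M)+2\eta\leq18\,\E\,\W(\mu_L,\rho'_M)+3\eta .
\]
Because $L$ is a function of $N$, the law of $\theta'$ given $L=l$ is $\rho_l$. So (\ref{eq:mix}) and (\ref{eq:residual}) give $\E\,\W(\mu_L,\rho_M')\leq r(L)$. Take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
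Call $b>0$ \emph{good} if every channel $L$ with $I(A;L)\leq b$ has a refinement $N$ with $I(A;N)\leq7b$ and $r(N)\leq r(L)/2$. Any $b$ exceeding the Shannon entropy of $A$ is good, since $N=(L,A)$ has zero residual.

Suppose that $2b$ and $14b$ are good, and let $I(A;L)\leq b$. If $r(L)=0$, take $N=L$. Otherwise, two successive refinements produce $M$ with $I(A;M)\leq98b$ and $r(M)\leq r(L)/4$. Apply Lemma \ref{lem:compress} with $k=98$. Since $18\cdot98/\lambda<1/4$, we obtain $N$ with $I(A;N)\leq7b$ and $r(N)\leq r(L)/2$. Hence $b$ is good. By downward induction over dyadic intervals, every $b>0$ is good.

A constant channel has residual $w$. So for each $b>0$ there is a channel $N$ with $I(A;N)\leq7b$ and $r(N)\leq w/2$. Let $\theta'$ be $\theta$ resampled from $N$. Then $I(\theta';X)\leq7b$, and (\ref{eq:pinsker}) gives
\[
w/2\leq w-r(N)=\E\scalar{\theta',X}\leq\sigma(\mu)\sqrt{14b}.
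\]
Letting $b\to0$ contradicts (\ref{eq:extremal}).
\end{proof}

\section{Remaining Details}

For a log-concave law $\mu$ and a ball $K$, the function $x\mapsto-\log\mu(x+K)$ takes values in $[0,\infty]$. It is convex by the Pr\'ekopa--Leindler inequality, and lower semi-continuous because $K$ is closed.

\begin{proof}[Proof of Theorem \ref{thm:typical}]
The left side of (\ref{eq:typical}) does not change when $\mu$ is translated. So it is enough to bound it from below by $\log\mu(K)$, assuming $\mu(K)>0$. Put $B_j=jB_2^n$ and $K_j=K\cap B_j$, and let $\mu_j$ be $\mu$ conditioned on $B_j$, for large $j$. Choose a symmetric polytope $K_j'$ with $K_j\subset K_j'\subset\frac{100}{86}K_j$. Proposition \ref{prop:compact} gives
\[
\int\log\mu_j(x+86K_j')\,d\mu_j(x)\geq\log\mu_j(K_j).
\]
Since $\mu_j(x+86K_j')\leq\mu(x+100K)/\mu(B_j)$, it follows that
\[
\frac1{\mu(B_j)}\int_{B_j}\log\mu(x+100K)\,d\mu(x)\geq\log\mu(K_j).
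\]
The integrand is non-positive, and monotone convergence yields (\ref{eq:typical}).

Jensen's inequality for the exponential function gives (\ref{eq:transfer}), since $\P(X-X'\in100K)=\E\mu(X+100K)$. Jensen's inequality for the convex function $-\log\mu(\cdot+100K)$ gives (\ref{eq:anderson}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X',Y'$ be independent copies of $X,Y$. The vector $\tilde X=X-X'$ is log-concave and symmetric. Since $X$ is centered, $Z_p(X)\subset Z_p(\tilde X)$, and so $Z_p(Y-Y')\subset2Z_p(Y)\subset Z_p(2\tilde X)$. Jensen's inequality and expansion in even moments give
\[
\Lambda_Y\leq\Lambda_{Y-Y'}\leq\Lambda_{2\tilde X}.
\]
Put $C_0=2\cdot10^4$ and $f(x)=-\log\P(\tilde X\in x+10^4K)$. Apply Proposition \ref{prop:convex}, then (\ref{eq:typical}) for $\tilde X$ and the ball $100K$, and finally (\ref{eq:transfer}):
\[
\E f(Y/C_0)\leq\E f(\tilde X)\leq-\log\P(\tilde X\in100K)\leq-\log\M_X(K).
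\]
Taking $\tilde X$ independent of $Y$, and using Jensen's inequality once more,
\[
\M_Y(10^4C_0K)\geq\P\big(Y\in C_0\tilde X+10^4C_0K\big)=\E e^{-f(Y/C_0)}\geq\M_X(K).
\]
This is the first assertion. The second follows from it and from (\ref{eq:anderson}) applied to $Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
\hfill
\begin{enumerate}
\item Apply Theorem \ref{thm:main} to the pairs $(X,Y/b)$ and $(Y,X/b)$. The comparison of moments follows from the resulting stochastic domination.
\item A standard Gaussian vector $G$ satisfies $c\sqrt pB_2^n\subset Z_p(G)\subset C\sqrt pB_2^n$. Apply Theorem \ref{thm:main} to $X$ and a suitable multiple of $G$, in either order.
\item The vector $S=(X+U(X'))/\sqrt2$ is isotropic and log-concave, and $Z_p(S)\subset\sqrt2\,b\sqrt pB_2^n$. The lower bound follows from the previous item. By \cite[Theorem 1.1]{KM}, outside a set of $U$ of measure $e^{-c_bn}$ we have $Z_p(S)\supset c_b\sqrt pB_2^n$ for $2\leq p\leq c_bn$. Since $Z_p(S)$ increases with $p$ and contains $B_2^n$, it follows that $Z_p(S)\supset c_b\sqrt{\min(p,n)}B_2^n$ for all $p\geq2$, after adjusting $c_b$. A vector $V$ uniformly distributed on $\sqrt nB_2^n$ satisfies $Z_p(V)\subset C\sqrt{\min(p,n)}B_2^n$. Theorem \ref{thm:main}, applied to $S$ and a multiple of $V$, gives the upper bound.\qedhere
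\end{enumerate}
\end{proof}

\end{document}
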